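\documentclass[12pt]{amsart}
\usepackage[letterpaper,margin=1.1in]{geometry}
\usepackage{amssymb}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{problem}[theorem]{Problem}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\face}{\mathrm{face}}
\newcommand{\cone}{\mathrm{cone}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\mD}[2]{\widetilde{\mathrm{D}}^{#1,#2}}
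\numberwithin{equation}{section}

\begin{document}

\title[A logarithmic singularity of a soap film]{A logarithmic singularity of a soap film: failure of Taylor's $C^{1,\alpha}$ theorem in higher codimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We construct an explicit two-dimensional Almgren minimal set in a ball of $\RR^4$ that approaches its tangent cone $Y\times Y$ at the exact rate $1/\log(1/r)$. Consequently, Taylor's theorem that soap films in $\RR^3$ are locally $C^{1,\alpha}$ images of minimal cones is false in every codimension greater than one. It also follows that $Y\times Y$ does not have David's full length property, which settles in the negative his question of whether every minimal cone has this property. We prove minimality with a calibration by nonlinear projections, which incorporates a logarithmic Hardy inequality.
\end{abstract}

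\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{s:intro}

This article concerns the speed at which a soap film approaches its tangent cones. Our model of a soap film is the one introduced by Almgren \cite{Alm76}.

\begin{definition}[minimal sets] Let $U\subseteq\RR^n$ be open, and let $E\subseteq U$ be a relatively closed set of locally finite $\cH^d$ measure.
\begin{itemize}
\item $E$ is a \emph{$d$-dimensional minimal set in $U$} if $\cH^d(E\setminus\varphi(E))\leq\cH^d(\varphi(E)\setminus E)$ for every Lipschitz map $\varphi:U\to U$ that is the identity outside a compact subset of $U$.
\item $E$ is \emph{reduced} if every ball centered on $E$ meets $E$ in a set of positive $\cH^d$ measure.
\end{itemize}
\end{definition}

The map $\varphi$ need not be injective, and $\varphi(E)$ is measured without multiplicity. Thus competitors may pinch sheets together and change the topology of $E$.

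Two-dimensional minimal sets are modeled at small scales on minimal cones. In their study of local set approximation, Badger and Lewis \cite[\S9.4]{BL} single out the class $\cM(n,2)$ of translates of two-dimensional minimal cones in $\RR^n$. For classes of model sets in general, they ask when approximation can be upgraded to a parameterization of higher regularity, such as $C^{1,\alpha}$ \cite[\S9.5]{BL}. For soap films, the history of this question is as follows.

\begin{example}[$n=3$: Taylor's theorem] Taylor \cite{Tay76} proved that near each of its points, a reduced two-dimensional minimal set in $\RR^3$ is the image under a $C^{1,\alpha}$ diffeomorphism of a plane, three half-planes meeting at $120^\circ$, or the cone over the edges of a regular tetrahedron. For a recent $\eps$-regularity theorem at the third cone, see Caselli and Lihn \cite{CL}.
\end{example}

\begin{example}[$n\geq4$: the full length property]\label{ex:david} David \cite{Dav09} extended Taylor's theorem to $\RR^n$ with bi-H\"older maps in place of diffeomorphisms, using the parameterization theorem of David, De Pauw, and Toro \cite{DDT}. In \cite{Dav10} he recovered $C^{1,\alpha}$ regularity under an extra hypothesis. A two-dimensional minimal cone meets the unit sphere in a net of geodesic arcs. The cone has the \emph{full length property} if, whenever a small displacement of the vertices produces a geodesic net that is longer by $h>0$, the cone over the new net admits a deformation in the unit ball that saves area at least $h/C$ (see \cite[Definition 2.10]{Dav10}). For minimal sets, \cite[Theorem 1.15]{Dav10} gives the following.
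\begin{quotation} If $E$ is a reduced two-dimensional minimal set in $U\subseteq\RR^n$ and some blow-up limit $X$ of $E$ at $x\in E$ has the full length property, then $E$ coincides near $x$ with $\Psi(X)$, where $\Psi$ is a $C^{1,\alpha}$ diffeomorphism for some $\alpha>0$ and $\Psi(0)=x$.
\end{quotation}
David verified the property for all minimal cones in $\RR^3$ and for the other examples known at the time. He left open whether every minimal cone has it \cite[\S\S1--2]{Dav10}.
\end{example}

\begin{example}[the cone $Y\times Y$] Let $Y\subset\RR^2$ be the union of three rays that meet at $120^\circ$. Liang \cite{Lia14} proved that $Y\times Y$ is a minimal cone in $\RR^4$. Her proof combines homology modulo $2$ with a product version of the paired calibrations of Lawlor and Morgan \cite{LM94}. For further product cones, see Huang, Liang, and Zhang \cite{HLZ}.
\end{example}

\begin{example}[integrability] For minimal submanifolds with a multiplicity one tangent cone that is smooth away from its vertex, Allard and Almgren \cite{AA81} obtained convergence at a power rate under an integrability hypothesis. Simon \cite{Sim83} obtained a logarithmic rate in general, and Adams and Simon \cite{AS88} constructed stationary examples for which the convergence is only logarithmic. This does not happen for two-dimensional area-minimizing currents, whose rate is a power in every codimension by a theorem of White \cite{Whi83}. Colombo, Edelen, and Spolaor \cite{CES} proved $C^{1,\alpha}$ regularity of stationary varifolds near integrable cones over geodesic nets, and raised the possibility that integrability fails in higher codimension.
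\end{example}

We show that Taylor's theorem breaks down as soon as the codimension is two. To state the result, we use the relative Walkup-Wets distance and the bilateral approximability of \cite{BL}:
$$\mD{0}{r}[A,A']=\frac1r\max\Big\{\sup_{x\in A\cap B(0,r)}\dist(x,A'),\ \sup_{x\in A'\cap B(0,r)}\dist(x,A)\Big\}$$
and $\Theta^\cS_A(0,r)=\inf_{A'\in\cS}\mD{0}{r}[A,A']$. Let $X=Y\times Y$, and let $\cX$ be the class of images of $X$ under orthogonal maps of $\RR^4$.

\begin{theorem}[a logarithmic singularity]\label{t:main} There is a reduced two-dimensional minimal set $E$ in an open ball about $0\in\RR^4$ with the following properties.
\begin{enumerate}[(i)]
\item Near the origin, $E=\Phi(X)$ for a $C^1$ diffeomorphism $\Phi$ with $\Phi(0)=0$ and $D\Phi(0)=I$. In particular, $X$ is the only blow-up limit of $E$ at $0$.
\item There is $C>1$ such that for all small $r>0$,
$$\frac{1}{C\log(1/r)}\leq\Theta^\cX_E(0,r)\leq\mD{0}{r}[E,X]\leq\frac{C}{\log(1/r)}.$$
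\item As $r\downarrow0$,
$$\frac{\cH^2(E\cap B(0,r))}{r^2}=\frac{9\pi}{4}+\frac{3\pi^3/16+o(1)}{\log^3(1/r)}.$$
\end{enumerate}
\end{theorem}

\begin{corollary}[failure of $C^{1,\alpha}$ regularity]\label{c:taylor} Let $d\geq2$ and $n\geq d+2$. There is a reduced $d$-dimensional minimal set $E'$ in an open ball about $0\in\RR^n$, with $0\in E'$, that has the following property. If $\Psi$ is a $C^1$ diffeomorphism that fixes $0$ and maps a cone with vertex $0$ onto $E'$ near $0$, then for some $c>0$ and all small $r$,
$$\sup_{|x|\leq r}|D\Psi(x)-D\Psi(0)|\geq\frac{c}{\log(1/r)}.$$
Thus $D\Psi$ is not H\"older continuous, nor even Dini continuous. In particular, Taylor's theorem for two-dimensional sets fails in $\RR^n$ for every $n\geq4$.
\end{corollary}

\begin{corollary}[failure of full length]\label{c:full} The minimal cone $Y\times Y$ does not have the full length property.
\end{corollary}

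The mechanism behind the example is a cubic degeneracy. If the two factors of $X$ are tilted away from each other so that each moves through an angle $\eps$, then the length of the geodesic net increases by $3\eps^3+O(\eps^5)$, while the angles at its vertices change only by $O(\eps^2)$. This suggests a surface along which $\eps$ decays like $1/\log(1/r)$, as in \cite{AS88}. After fixing notation in \S\ref{s:notation}, we write down such a surface in closed form in \S\ref{s:surface}. Most of the paper is then spent proving that it is minimal against all Lipschitz deformations. In \S\ref{s:proj}, we reduce minimality to the existence of nine compatible exact $2$-forms of comass one. We construct these forms up to a small error in \S\ref{s:approx} and remove the error in \S\ref{s:hardy}. The results stated above are deduced in \S\ref{s:app}, which ends with two open problems.

Two tools deserve mention. The first is a nonlinear version of Liang's argument (Theorem \ref{t:cal}). The nine linear projections, the count modulo $2$, and the inequality in Lemma \ref{l:liang} come from \cite{Lia14}. The new point is that every small compatible perturbation of her calibration is produced by averaging four families of nonlinear projections. The second tool is a family of $1$-forms that encodes a logarithmic Hardy inequality for all competitors at once (Lemma \ref{l:hardy}). The idea of using a Hardy inequality to pass from a cone to nearby surfaces is familiar from the work of Hardt and Simon \cite{HS85} on strictly stable cones. In dimension two, however, the inequality is critical because of translations. The room that it leaves is of order $1/\log^2(1/r)$, which is exactly the size of the curvature of our surface. We therefore need a cancellation at that order, which is supplied by Lemma \ref{l:junction}.

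\section{The cone $Y\times Y$ and logarithmic scales}\label{s:notation}

Fix unit vectors $u_0,u_1,u_2\in\RR^2$ with sum zero, and let $u_k^\perp$ be the rotation of $u_k$ by $90^\circ$. Indices $i,j,k,l$ range over $\mathbb{Z}/3$. We write points of $\RR^4$ as $x=(x',x'')\in\RR^2\times\RR^2$ and put $r=|x|$ and $S(x',x'')=(x'',x')$. Let $e_k=(u_k,0)$ and $f_l=(0,u_l)$, and define linear functions
$$s_k=x'\cdot u_k,\qquad m_k=x'\cdot u_k^\perp,\qquad t_l=x''\cdot u_l,\qquad n_l=x''\cdot u_l^\perp.$$
The cone $X$ is the union of the nine \emph{faces} $Q_{kl}=\{se_k+tf_l:s,t\geq0\}$, which meet in threes along the six \emph{edges} $\RR_+e_k$ and $\RR_+f_l$. The face $Q_{kl}$ lies in the plane $\{m_k=n_l=0\}$, which we orient by $\tau_{kl}=e_k\wedge f_l$.

\begin{definition}[balanced families] A family $(\beta_{kl})$ of nine vectors or forms is \emph{balanced} if $\sum_k\beta_{kl}=0$ for every $l$ and $\sum_l\beta_{kl}=0$ for every $k$.
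\end{definition}

We measure the distance to a fixed face $Q_{kl}$ in two scale-invariant ways. For $x\neq0$, put
$$\mu'=\frac{|x'|-s_k}{r},\qquad\mu''=\frac{|x''|-t_l}{r},\qquad a'=\frac{|x'|\mu'}{r},\qquad a''=\frac{|x''|\mu''}{r},$$
$$D=(a'+a'')^{1/2},\qquad\Delta=(\mu'^2+\mu''^2)^{1/2}.$$
The dependence on $(k,l)$ is suppressed. Both $D$ and $\Delta$ are bounded and vanish exactly on $Q_{kl}$. The distance from $x$ to $|x'|e_k+|x''|f_l$ is $\sqrt2\,rD$. Combining this with the Cauchy-Schwarz inequality and the bounds $\mu'^2\leq2a'$ and $\mu''^2\leq 2a''$, we get
\begin{equation}\label{e:D}\dist(x,Q_{kl})\leq\sqrt2\,rD,\qquad D^2\leq\Delta\leq\sqrt2\,D.\end{equation}

All constructions below take place in a punctured ball about the origin, which we shrink finitely many times without comment. Define an increasing function $\eps=\eps(r)$ for small $r>0$ by
$$\eps\big(\rho\log(1/\rho)\big)=\frac{\pi}{2\log(1/\rho)}.$$
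Then $\eps(r)\log(1/r)\to\pi/2$ as $r\downarrow0$, and
\begin{equation}\label{e:eps}r\eps'(r)=\frac{2\eps^2}{\pi-2\eps},\qquad\text{so that}\qquad\frac2\pi\eps^2\leq r\eps'(r)\leq\eps^2.\end{equation}

\begin{definition}[estimates with derivatives] For a smooth function or tensor $F$, we write $F=\cO(\eps^pr^q)$ if $|\nabla^NF|\leq C_N\eps^pr^{q-N}$ for every $N\geq0$. The usual symbol $O(\cdot)$ carries no information about derivatives.
\end{definition}

By \eqref{e:eps}, $\eps=\cO(\eps)$ and $\nabla\eps=\cO(\eps^2r^{-1})$. Maps of the form $\id+\cO(\eps r)$ are closed under composition and inversion, and composing with them preserves $\cO$ estimates. Replacing the argument $r$ of $\eps$ by a comparable function of class $\cO(r)$ changes $\eps$ by $\cO(\eps^2)$. Unless stated otherwise, cutoff functions and partitions of unity are smooth away from $0$ and homogeneous of degree zero. Finally, let
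\begin{equation}\label{e:L}L(x)=x-\eps(|x|)Sx,\qquad\text{so that}\qquad DL=I-\eps S+\cO(\eps^2).\end{equation}

\section{An explicit stationary surface}\label{s:surface}

In this section, we define the set $E$, check that it is stationary, and straighten it by a diffeomorphism.

For small $z=z_1+iz_2=\rho e^{i\theta}$ with $-\pi/4<\theta<3\pi/4$, write $\ell=\log(1/\rho)$. For $k\neq l$, define
\begin{equation}\label{e:F}F_{kl}(z)=\Big(z_1\ell-z_2\big(\tfrac\pi2-\theta\big)\Big)e_k+\big(z_2\ell-z_1\theta\big)f_l-\frac\pi2\big(z_1f_k+z_2e_l\big).\end{equation}

\begin{definition}[the set $E$] For $k\neq l$, let $E_{kl}$ be the image under $F_{kl}$ of the quadrant $0\leq\theta\leq\pi/2$, together with the origin. Let $E_{kk}=L(Q_{kk})$, which is a region in the plane $\Pi_k$ spanned by $e_k$ and $f_k$. Near the origin, we put $E=\bigcup_{k,l}E_{kl}$.
\end{definition}

Setting $\theta=0$ and $\theta=\pi/2$ in \eqref{e:F}, we find
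\begin{equation}\label{e:edges}F_{kl}(\rho)=L(\rho\ell\,e_k),\qquad F_{kl}(i\rho)=L(\rho\ell\,f_l).\end{equation}
Thus every $E_{kl}$ is bounded by the plane curves $L(\RR_+e_k)\subset\Pi_k$ and $L(\RR_+f_l)\subset\Pi_l$. We call these six curves the \emph{spines} of $E$. The set $E$ is invariant under permutations of $u_0,u_1,u_2$, acting on both factors. It is also invariant under $S$, because $SF_{kl}(z_1,z_2)=F_{lk}(z_2,z_1)$. Let $\widetilde E_{kl}$ be the continuation of $E_{kl}$ given by the full range of $\theta$ when $k\neq l$, and by $\Pi_k$ when $k=l$.

\begin{lemma}[stationarity]\label{l:stat} Each $\widetilde E_{kl}$ has zero mean curvature. Along each spine, the inner unit conormals of the three adjacent faces have sum zero.
\end{lemma}

\begin{proof} Let $k\neq l$ and $F=F_{kl}$. The coefficients of $e_k$ and $f_l$ in \eqref{e:F} are $\operatorname{Re}(z(i\pi/2-\log z))$ and $\operatorname{Im}(-z\log z)$, so $F$ is harmonic. With $\lambda=\ell-1$,
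$$\partial_1F=\lambda e_k-\theta f_l-\tfrac\pi2f_k,\qquad\partial_2F=\lambda f_l-(\tfrac\pi2-\theta)e_k-\tfrac\pi2e_l.$$
Since $e_k\cdot e_l=f_k\cdot f_l=-1/2$, we have
$$|\partial_1F|^2=|\partial_2F|^2=\lambda^2+\tfrac{\pi^2}4-\theta(\tfrac\pi2-\theta),\qquad\partial_1F\cdot\partial_2F=0.$$
Hence $F$ is a conformal harmonic immersion, and its mean curvature vanishes.

Consider the spine $\theta=0$, whose tangent vector is $\lambda e_k-\frac\pi2f_k$. Multiply all unit conormals by $(\lambda^2+\pi^2/4)^{1/2}$. The conormal of $E_{kl}$, $l\neq k$, becomes $\lambda f_l-\frac\pi2(e_k+e_l)$, and the sum over the two values of $l$ is $-(\lambda f_k+\frac\pi2e_k)$. The conormal of the planar face $E_{kk}$ becomes $\lambda f_k+\frac\pi2e_k$. The total is zero. The other three spines are obtained by applying $S$.
\end{proof}

\begin{lemma}[straightening]\label{l:straight} Each $\widetilde E_{kl}$ is parameterized, on a sector slightly larger than $Q_{kl}$, by a map $G_{kl}=L+\cO(\eps^2r)$. Moreover, there is a map $\Phi=L+\cO(\eps^2r)$, defined in a punctured ball of $\RR^4$, such that $\Phi=L$ on the edges of $X$ and $\Phi(Q_{kl})=E_{kl}$ near $0$ for all $k,l$.
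\end{lemma}

\begin{proof} Take $G_{kk}=L$. For $k\neq l$, identify $z$ with $z_1e_k+z_2f_l$, and write $F_{kl}(z)=P(z)-\frac\pi2Sz$, where $P(z)$ consists of the first two terms of \eqref{e:F}. Put $\zeta=z\ell$, so that $z=\frac2\pi\eps(|\zeta|)\zeta$. The difference $P-\zeta$ is $\rho$ times a smooth function of $\theta$. As a function of $\zeta$, therefore, $P=\id+\cO(\eps r)$. Inverting this map gives $z=\frac2\pi\eps(|P|)P+\cO(\eps^2r)$ as a function of $P$. Hence $G_{kl}=F_{kl}\circ P^{-1}$ equals $L+\cO(\eps^2r)$. The map $P$ preserves the quadrant, and $G_{kl}=L$ on the edges by \eqref{e:edges}.

Write $L^{-1}\circ G_{kl}=\id+K_{kl}$. Then $K_{kl}=\cO(\eps^2r)$, and $K_{kl}$ vanishes on the edges. Use coordinates $(s,t)$ on each face, and consider the edge $\RR_+f_l$, where $s=0$. The three vectors $v_k(t)=e_k+\partial_sK_{kl}(0,t)$ are linearly dependent modulo $f_l$, because the three tangent planes along a spine span a space of dimension three by Lemma \ref{l:stat}. Their projections to the first factor are $u_k+\cO(\eps^2)$ and satisfy only one linear relation. It follows that
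$$\sum_kc_k(t)v_k(t)=c(t)f_l,\qquad\text{where }c_k=1+\cO(\eps^2)\text{ and }c=\cO(\eps^2).$$
Precompose $G_{kl}$ with a map that equals $(s,t)\mapsto(c_ks,\,t-cs/3)$ near this edge and is cut off to the identity outside a thin sector. Do the same at every edge. The new maps $K_{kl}$ have the properties listed above, and in addition $\sum_k\partial_sK_{kl}(0,t)=0$.

We can now write $K_{kl}(s,t)=sM(t)u_k+s^2H_k(s,t)$ near $\RR_+f_l$, where $M(t):\RR^2\to\RR^4$ is linear, $M=\cO(\eps^2)$, and $H_k=\cO(\eps^2r^{-1})$. On $Q_{kl}$ we have $m_k=0$ and $m_{k+1}m_{k+2}=-\frac34s^2$. Therefore
$$M(t_l)x'-\frac43\sum_km_{k+1}m_{k+2}H_k(s_k,t_l)$$
is an extension of class $\cO(\eps^2r)$ of the three maps $K_{kl}$ to a conical neighborhood of the edge. The edges $\RR_+e_k$ are treated in the same way. Near the interior of a face, extend $K_{kl}$ by composing with the orthogonal projection, and away from $X$ use $0$. A partition of unity yields $K=\cO(\eps^2r)$ with $K=K_{kl}$ on every $Q_{kl}$. Put $\Phi=L\circ(\id+K)$.
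\end{proof}

Since $D\Phi=I+O(\eps)$, setting $\Phi(0)=0$ produces a $C^1$ diffeomorphism with $D\Phi(0)=I$. This proves Theorem \ref{t:main}(i) and shows that $E$ is reduced.

\section{Calibration by nonlinear projections}\label{s:proj}

Our goal in this section is a criterion for the minimality of a $C^1$ perturbation of $X$. Given a diffeomorphism $\Phi$, let $g$ denote the pullback of the Euclidean metric by $\Phi$.

\begin{theorem}[calibration criterion]\label{t:cal} There is $\delta_0>0$ with the following property. Let $B\subset\RR^4$ be an open ball about $0$, and let $\Phi:B\to\RR^4$ be a $C^1$ map with $|D\Phi-I|\leq\delta_0$. Let $(\beta_{kl})$ be a balanced family of $1$-forms on $B$ whose coefficients are $\delta_0$-Lipschitz on $B$ and $C^1$ on $B\setminus\{0\}$. Suppose that on $B\setminus\{0\}$, the forms $\omega_{kl}=ds_k\wedge dt_l+d\beta_{kl}$ satisfy
\begin{enumerate}[(a)]
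\item $|\omega_{kl}(\tau)|\leq|\tau|_g$ for every simple $2$-vector $\tau$, and
\item $\omega_{kl}(\tau_{kl})=|\tau_{kl}|_g$ at every point of $Q_{kl}$.
\end{enumerate}
Then $\Phi(X\cap B)\times\RR^N$ is a minimal set in $\Phi(B)\times\RR^N$ for every $N\geq0$.
\end{theorem}

Call $I\subseteq(\mathbb{Z}/3)^2$ \emph{even} if each row and each column contains an even number of its elements. An even set is determined by a $2\times2$ corner, so there are sixteen of them. They are the empty set, the nine \emph{blocks} $I_{kl}=\{(i,j):i\neq k,\ j\neq l\}$, and the six complements of graphs of permutations. The next inequality goes back to Liang \cite{Lia14}. We include a proof because we need the case of equality.

\begin{lemma}\label{l:liang} If $I$ is even and $\tau$ is a unit simple $2$-vector, then
$$\sum_{(i,j)\in I}|dm_i\wedge dn_j(\tau)|\leq3.$$
Equality is possible only if $I=I_{kl}$ and $\tau=\pm\tau_{kl}$ for some $k,l$.
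\end{lemma}

\begin{proof} For $p\in\RR^2$, the vector $\hat p=(|p\cdot u_i^\perp|)_i\in\RR^3$ has length $\sqrt{3/2}\,|p|$. If $I$ is nonempty, its indicator matrix has operator norm $2$. Hence
\begin{equation}\label{e:pq}\sum_{(i,j)\in I}\hat p_i\hat q_j\leq3|p||q|\qquad\text{for all }p,q\in\RR^2.\end{equation}
Suppose that equality holds and $p,q\neq0$. If $I$ is the complement of a permutation, then $\hat p$ must have three equal entries. This is impossible, since $\sum_ip\cdot u_i^\perp=0$. So $I=I_{kl}$, and then $\hat p_k=\hat q_l=0$. That is, $p$ is parallel to $u_k$ and $q$ is parallel to $u_l$.

Write $\tau=v\wedge w$ with $v,w$ orthonormal. Applying \eqref{e:pq} to $(v',w'')$ and $(w',v'')$ bounds the sum in the lemma by $3(|v'||w''|+|w'||v''|)\leq3$. Equality forces $|v'|=|w''|$ and $|w'|=|v''|$, and then forces $v$ and $w$ to lie in the plane of $Q_{kl}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:cal}] Let $\sigma_{ik}=\frac2{\sqrt3}u_i^\perp\cdot u_k$, which is $0$ if $i=k$ and $\pm1$ otherwise. Then
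\begin{equation}\label{e:sigma}\sum_i\sigma_{ik}=0,\qquad\sum_i\sigma_{ik}u_i^\perp=\sqrt3\,u_k,\qquad\sum_i\sigma_{ik}\sigma_{ik'}=\begin{cases}2&\text{if }k=k',\\-1&\text{if }k\neq k'.\end{cases}\end{equation}
We will choose an absolute constant $\delta>0$, and then take $\delta_0\leq\delta^2$. Put $\gamma_{ij}=\frac13\sum_{k,l}\sigma_{ik}\sigma_{jl}\beta_{kl}$. For each $(i,j)$, there are unique functions $\psi_1,\dots,\psi_4$ such that
$$4\gamma_{ij}=\psi_1\,dn_j+\psi_2\,d(n_j+\delta s_i)-\psi_3\,dm_i-\psi_4\,d(m_i+\delta t_j).$$
They are $C\delta$-Lipschitz, and we extend them to $\RR^4$ with the same bound. Define four maps $\RR^4\to\RR^2$ by
\begin{align*}h^1_{ij}&=(m_i+\psi_1,\ n_j),&h^2_{ij}&=(m_i+\psi_2,\ n_j+\delta s_i),\\ h^3_{ij}&=(m_i,\ n_j+\psi_3),&h^4_{ij}&=(m_i+\delta t_j,\ n_j+\psi_4).\end{align*}
Let $J^\nu_{ij}$ be the pullback of the area form of $\RR^2$ by $h^\nu_{ij}$. Then $J^\nu_{ij}=dm_i\wedge dn_j+O(\delta)$, and
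$$\frac14\sum_\nu J^\nu_{ij}=dm_i\wedge dn_j+\frac\delta4\big(dm_i\wedge ds_i+dt_j\wedge dn_j\big)+d\gamma_{ij}.$$
The middle term does not depend on $(i,j)$. Since $(\beta_{kl})$ is balanced, \eqref{e:sigma} gives
\begin{equation}\label{e:avg}\frac1{12}\sum_\nu\sum_{i,j}\sigma_{ik}\sigma_{jl}J^\nu_{ij}=\omega_{kl}.\end{equation}

We claim that if $\delta$ is small, then for every even set $I$ and simple $2$-vector $\tau$,
\begin{equation}\label{e:point}\frac1{12}\sum_\nu\sum_{(i,j)\in I}|J^\nu_{ij}(\tau)|\leq|\tau|_g\qquad\text{on }B\setminus\{0\},\end{equation}
with equality at points of $Q_{kl}$ when $I=I_{kl}$ and $\tau=\tau_{kl}$. Indeed, $dm_i\wedge dn_j(\tau_{kl})=\frac34\sigma_{ik}\sigma_{jl}$. So if $I=I_{kl}$ and the unit $2$-vector $\pm\tau$ lies in a fixed small neighborhood of $\tau_{kl}$, then $J^\nu_{ij}(\pm\tau)$ has the sign of $\sigma_{ik}\sigma_{jl}$ for all $(i,j)\in I$. By \eqref{e:avg}, the left side of \eqref{e:point} is then $|\omega_{kl}(\tau)|$, and (a) and (b) apply. In all remaining cases, Lemma \ref{l:liang} and compactness bound the left side by $(1-c+C\delta)|\tau|$ with an absolute constant $c>0$. This proves the claim.

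Now assume that $N=0$. Conjugating by $\Phi$, we must show that $\cH^2_g(X\cap B')\leq\cH^2_g(Z)$, where $Z=\varphi(X\cap B')$, $B'\Subset B$ is a concentric ball, and $\varphi$ is a Lipschitz map that sends $B'$ into itself and is the identity outside $B'$. The set $Z$ is rectifiable. Let $\tau_y$ be a Euclidean unit $2$-vector tangent to $Z$ at $y$. Put
$$X_{ij}=\bigcup_{k\neq i,\ l\neq j}Q_{kl},\qquad Z_{ij}=\{y\in Z:\#(\varphi^{-1}(y)\cap X_{ij}\cap B')\text{ is finite and odd}\}.$$
For $\cH^2$-almost every $y\in Z$, the set $\varphi^{-1}(y)\cap X$ is finite and misses the edges. A point in the interior of $Q_{kl}$ belongs to $X_{ij}$ exactly when $(i,j)\in I_{kl}$. Hence $I(y)=\{(i,j):y\in Z_{ij}\}$ is a sum of blocks modulo $2$, and so it is even for almost every $y$.

The linear map $(m_i,n_j)$ restricts to a bi-Lipschitz map of $X_{ij}$ onto $\RR^2$. If $\delta$ is small, the same is true of $h=h^\nu_{ij}$. The Lipschitz map $h\circ\varphi\circ(h|_{X_{ij}})^{-1}$ of $\RR^2$ is the identity outside the bounded set $h(X_{ij}\cap B')$. It has degree one, so almost every point has an odd number of preimages. For points of $h(X_{ij}\cap B')$, all preimages lie in $h(X_{ij}\cap B')$. It follows that $h(Z_{ij})$ covers almost all of $h(X_{ij}\cap B')$. By the area formula,
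$$\sum_{k\neq i,\ l\neq j}\int_{Q_{kl}\cap B'}|J^\nu_{ij}(\tau_{kl})|\,d\cH^2=|h(X_{ij}\cap B')|\leq\int_{Z_{ij}}|J^\nu_{ij}(\tau_y)|\,d\cH^2(y).$$
Sum over $i,j,\nu$ and divide by $12$. By \eqref{e:point} and its case of equality, the left side becomes $\cH^2_g(X\cap B')$, and the right side is at most $\cH^2_g(Z)$.

For $N>0$, repeat the argument with $X_{ij}\times\RR^N$ and $h^\nu_{ij}\times\id$, replacing $B'$ by its product with a large ball. The Jacobian of $h^\nu_{ij}\times\id$ on a simple $(2+N)$-vector $\tau$ is $|J^\nu_{ij}(\tau')|$, where $\tau'$ is the contraction of $\tau$ with the volume form of $\RR^N$. This $\tau'$ is a simple $2$-vector of $\RR^4$, and $|\tau'|_g$ is at most the norm of $\tau$ in the product metric. So \eqref{e:point} applies as before.
\end{proof}

\section{An approximate calibration}\label{s:approx}

From now on, $\Phi$ is the map in Lemma \ref{l:straight}. The natural candidate for $\omega_{kl}$ is the $2$-form
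$$\Omega_{kl}(\tau)=\frac{\langle\tau,\tau_{kl}\rangle_g}{|\tau_{kl}|_g}.$$
These forms satisfy (a) and (b) in Theorem \ref{t:cal}, but they need not be closed or balanced. In this section, we approximate them by a balanced family of exact forms, with errors of the following type.

\begin{definition}[small and negligible forms] A $2$-form $\eta$ is \emph{$(k,l)$-small} if
$$|\eta|\leq C\eps^2D\qquad\text{and}\qquad|\eta(\tau_{kl})|\leq C(\eps^3D^2+\eps^2D\Delta).$$
A $1$-form $\gamma$ of class $C^1$ is \emph{$(k,l)$-negligible} if $|\gamma|+r|\nabla\gamma|\leq C\eps^2r$ and $d\gamma$ is $(k,l)$-small.
\end{definition}

For a $2$-vector $\tau$, let $\tau^\flat$ be the Euclidean dual $2$-form. Let $J_\tau$ be the skew-symmetric map that depends linearly on $\tau$ and satisfies $J_{v\wedge w}y=(y\cdot v)w-(y\cdot w)v$. The forms $\alpha^0_{kl}=\frac12J_{\tau_{kl}}x\cdot dx$ are balanced, and $d\alpha^0_{kl}=ds_k\wedge dt_l$.

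\begin{theorem}[approximate calibration]\label{t:approx} There is a balanced family $(\alpha_{kl})$ of $C^1$ forms on a punctured ball such that $d\alpha_{kl}-\Omega_{kl}$ is $(k,l)$-small and
$$|\alpha_{kl}-\alpha^0_{kl}|+r|\nabla(\alpha_{kl}-\alpha^0_{kl})|\leq C\eps r.$$
\end{theorem}

The proof requires three lemmas. The first lists the corrections that we may make.

\begin{lemma}\label{l:negl} Let $p_N$ denote any monomial of degree $N$ in $m_k$ and $n_l$. The following $C^1$ forms $\gamma$ are $(k,l)$-negligible.
\begin{enumerate}[(N1)]
\item Any $\gamma$ with $|\gamma|+r|\nabla\gamma|\leq C\eps^2r$ that vanishes in a conical neighborhood of $Q_{kl}$.
\item $\gamma=p_2\,d\psi$, where $d\psi=\cO(\eps^2r^{-1})$.
\item $\gamma=p_2\psi$ with a $1$-form $\psi=\cO(\eps^3r^{-1})$, or $\gamma=p_3\psi$ with $\psi=\cO(\eps^2r^{-2})$.
\item Any $\gamma$ with $|\gamma|+|x'||\nabla\gamma|\leq C\eps^2|x'|^3r^{-2}$ that is supported where $|x'|\leq C(|x'|-s_k)$; likewise with $x''$ and $t_l$ in place of $x'$ and $s_k$.
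\end{enumerate}
\end{lemma}

\begin{proof} In case (N1), $D$ and $\Delta$ are bounded below on the support of $\gamma$. By \eqref{e:D}, $|p_N|\leq C(rD)^N$ and $|dp_N|\leq C(rD)^{N-1}$. Also, $dp_N$ annihilates $e_k$ and $f_l$. Thus $d\gamma(\tau_{kl})=0$ in case (N2). In case (N3), $d\gamma(\tau_{kl})=p_N\,d\psi(\tau_{kl})$ is $O(\eps^3D^2)$ or $O(\eps^2D^3)$, and $D^3\leq D\Delta$. In case (N4), $|x'|\leq Cr\Delta$ on the support, so $|d\gamma|\leq C\eps^2\Delta^2\leq C\eps^2D\Delta$. The remaining bounds are immediate.
\end{proof}

We next calibrate each face separately. We use $y=\Phi(x)$ for points of the space that contains $E$. Put
$$\tau^\eps_{kl}=(e_k-\eps f_k)\wedge(f_l-\eps e_l),\qquad\alpha^\cone_{kl}=\tfrac12J_{\tau^\eps_{kl}}y\cdot dy,\qquad\text{where }\eps=\eps(|y|).$$
Both families are balanced, and $|\tau^\eps_{kl}|=1+\cO(\eps^2)$.

By Lemma \ref{l:straight}, $\widetilde E_{kl}$ is the graph of a function of class $\cO(\eps r)$ over a sector larger than $Q_{kl}$. Hence the nearest point projection $\pi_{kl}$ onto $\widetilde E_{kl}$ is defined in a conical neighborhood of $Q_{kl}$, and it differs from the linear projection by $\cO(\eps r)$. Let $T_{kl}(y)$ be the unit tangent $2$-vector of $\widetilde E_{kl}$ at $\pi_{kl}(y)$, oriented so that it is close to $\tau_{kl}$. By \eqref{e:L} and Lemma \ref{l:straight},
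\begin{equation}\label{e:T}T_{kl}=\tau^\eps_{kl}+\cO(\eps^2).\end{equation}
In particular, the second fundamental form $A$ of $\widetilde E_{kl}$ is $\cO(\eps^2r^{-1})$.

Because the mean curvature vanishes, the $\RR^4$-valued $1$-form $J_{T_{kl}}dy$ is closed on $\widetilde E_{kl}$. Let $V_{kl}$ be its primitive that tends to $0$ at the origin; this is the conjugate minimal surface. Extend it by $V_{kl}=V_{kl}\circ\pi_{kl}$, and set $\alpha^\face_{kl}=\frac12V_{kl}\cdot dy$. Finally, fix a cutoff $\chi_{kl}$ that is supported in the domain of $\pi_{kl}$ and equals $1$ in a conical neighborhood of $Q_{kl}$. Define
$$\alpha^1_{kl}=\Phi^*\big(\chi_{kl}\alpha^\face_{kl}+(1-\chi_{kl})\alpha^\cone_{kl}\big).$$

\begin{lemma}[faces]\label{l:face} We have $V_{kl}=J_{\tau^\eps_{kl}}y+\cO(\eps^2r)$, and hence $\alpha^1_{kl}=\Phi^*\alpha^\cone_{kl}+\cO(\eps^2r)$. The form $d\alpha^1_{kl}-\Omega_{kl}$ is $(k,l)$-small.
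\end{lemma}

\begin{proof} Omit the indices $k,l$ from $V$, $T$, $\pi$, and $\tau^\eps$. Let $w=y-\pi(y)$. Let $A_w$ be the shape operator in the direction $w$, extended by zero on normal vectors. On tangent vectors $D\pi=(I-A_w)^{-1}$, and on normal vectors $D\pi=0$. Thus
\begin{equation}\label{e:DV}DV=J_T(I-A_w)^{-1}.\end{equation}
By \eqref{e:T}, the derivative of $V-J_{\tau^\eps}y$ is $\cO(\eps^2)$. Integrating along rays from the origin gives the first assertion.

Let $\widehat T=D\Phi(\tau_{kl})/|D\Phi(\tau_{kl})|$, so that $\Omega_{kl}=\Phi^*\widehat T^\flat$. We have $\widehat T=\tau^\eps+\cO(\eps^2)$ and $d\alpha^\cone_{kl}=(\tau^\eps)^\flat+\cO(\eps^2)$. Therefore $d\alpha^1_{kl}-\Omega_{kl}=\cO(\eps^2)$, which suffices outside any conical neighborhood of $Q_{kl}$.

Near $Q_{kl}$, formula \eqref{e:DV} gives $d\alpha^\face_{kl}=\Lambda T^\flat$, where $2\Lambda$ is the trace of $(I-A_w)^{-1}$ on the tangent plane. Since $\tr A_w=0$ and $|w|\leq CrD$, we get $\Lambda=1+O(\eps^4D^2)$. The difference $T\circ\Phi-\widehat T$ is $\cO(\eps^2)$ and vanishes on $Q_{kl}$, so it is $O(\eps^2D)$ by \eqref{e:D}. As both terms have unit length, their inner product is $1-O(\eps^4D^2)$. Thus $\eta=d\alpha^1_{kl}-\Omega_{kl}$ satisfies $|\eta|\leq C\eps^2D$ and $|\eta(\tau_{kl})|\leq C\eps^4D^2$.
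\end{proof}

The family $(\alpha^1_{kl})$ is not balanced. Along each edge, the defect has a quadratic term that is too large to be negligible. We cancel these terms for all six edges with one correction.

The spine $t\mapsto L(tf_l)$ lies in the plane $\Pi_l$. Hence its curvature vector is $\kappa(t)$ times the inner unit conormal of $E_{ll}$, where $\kappa=\cO(\eps^2t^{-1})$. By symmetry, the same function $\kappa$ serves for all six spines. Define
\begin{equation}\label{e:alpha2}\alpha^2_{kl}=\alpha^1_{kl}+\tfrac12(u_k\cdot u_l)(m_k^2-n_l^2)\,\kappa(r)\,dr.\end{equation}
The added term is $(k,l)$-negligible by (N2).

\begin{lemma}[junctions]\label{l:junction} Fix $l$ and let $R=\sum_k\alpha^2_{kl}$. Then $R=\cO(\eps^2r)$, and the coefficients of $R$ and their first derivatives vanish on the edge $\RR_+f_l$. Moreover, the quadratic Taylor polynomial of the function
$$v\mapsto R_{tf_l+v}(f_l),\qquad v\perp f_l,$$
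has coefficients of class $\cO(\eps^3t^{-1})$. The analogous statements hold for $\sum_l\alpha^2_{kl}$ along $\RR_+e_k$.
\end{lemma}

\begin{proof} The bound on $R$ follows from Lemma \ref{l:face}, since $(\alpha^\cone_{kl})$ is balanced. Near the edge, $\sum_k\alpha^1_{kl}=\Phi^*(\frac12W\cdot dy)$, where $W=\sum_kV_{kl}=\cO(\eps^2r)$. Along the spine, let $\bt$ be the unit tangent pointing away from $0$, let $\nu_k$ be the inner unit conormal of $E_{kl}$, and let $\vec\kappa=\kappa\nu_l$ be the curvature vector. Then $T_{kl}=\nu_k\wedge\bt$ and $\sum_k\nu_k=0$. By \eqref{e:DV}, $DW=0$ on the spine. Since $W$ tends to $0$ at the origin, $W=0$ on the spine as well.

We now compute second derivatives. Fix a point $y$ of the spine and one adjacent face, and omit the indices. Let $v\perp\bt$, and write $v=s\nu+w$ with $w$ normal to the face. Then
$$T(y+v)=\nu\wedge\bt+s\big(A(\nu,\nu)\wedge\bt+\nu\wedge A(\nu,\bt)\big)+O(|v|^2).$$
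Inserting this in \eqref{e:DV}, and using $A(\nu,\nu)=-A(\bt,\bt)$, we obtain
$$\bt\cdot DV(y+v)v=s+2s\,w\cdot A(\nu,\nu)+O(|v|^3)=s-2s\,w\cdot\vec\kappa+O(|v|^3).$$
So the quadratic part of $\bt\cdot V(y+v)$ is $-s\,w\cdot\vec\kappa=-s\,v\cdot\vec\kappa+s^2\,\nu\cdot\vec\kappa$. Now sum over the three faces. The first terms cancel, and $\nu_k\cdot\nu_l=u_k\cdot u_l$. Hence
$$\tfrac12\,\bt\cdot D^2W(y)(v,v)=\kappa\sum_k(u_k\cdot u_l)(v\cdot\nu_k)^2.$$
This identity holds for all $v\in\RR^4$, since neither side changes when a multiple of $\bt$ is added to $v$.

On the edge, $D\Phi=I+\cO(\eps)$, $D\Phi f_l$ is parallel to $\bt$, and $\nu_k=e_k+\cO(\eps)$. Therefore, up to coefficients of class $\cO(\eps^3t^{-1})$, the quadratic part of $\sum_k\alpha^1_{kl}(f_l)$ is
$$\tfrac12\kappa(t)\sum_k(u_k\cdot u_l)s_k^2=-\tfrac12\kappa(t)\sum_k(u_k\cdot u_l)m_k^2.$$
Here we used $s_k^2+m_k^2=|x'|^2$ and $\sum_ku_k\cdot u_l=0$. When the added terms in \eqref{e:alpha2} are summed over $k$, the terms containing $n_l^2$ drop out, and the terms containing $m_k^2$ cancel the displayed expression.

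Along $\RR_+e_k$, we have $T_{kl}=\bt\wedge\nu_l$, so the same computation holds with the opposite sign. This matches the sign of $n_l^2$ in \eqref{e:alpha2}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:approx}] Let $\xi_{kl}=\alpha^2_{kl}-\Phi^*\alpha^\cone_{kl}=\cO(\eps^2r)$. It suffices to find a balanced family $(\tilde\xi_{kl})$ such that each $\xi_{kl}-\tilde\xi_{kl}$ is $(k,l)$-negligible. Indeed, $\Phi^*\alpha^\cone_{kl}=\alpha^0_{kl}+\cO(\eps r)$, so $\alpha_{kl}=\Phi^*\alpha^\cone_{kl}+\tilde\xi_{kl}$ then has the required properties by Lemma \ref{l:face}.

Choose a finite partition of unity in which each function $\chi$ is of one of two kinds. Either the support of $\chi$ meets at most one face away from $0$, or $\chi$ is supported in a thin circular cone around an edge and equals $1$ near that edge. We treat each family $(\chi\xi_{kl})$ separately and add the results. We use the following observation. If $\zeta_0+\zeta_1+\zeta_2=0$ and $l$ is fixed, then
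\begin{equation}\label{e:complete}\tilde\xi_{kl}=\zeta_k,\qquad\tilde\xi_{kl'}=-\tfrac12\zeta_k\quad(l'\neq l)\end{equation}
defines a balanced family.

Suppose first that the support of $\chi$ meets no face other than $Q_{kl}$. Use \eqref{e:complete} with $\zeta_k=\chi\xi_{kl}$ and $\zeta_{k'}=-\zeta_k/2$ for $k'\neq k$. The error in position $(k,l)$ is zero, and the other eight errors are of type (N1).

Suppose next that $\chi$ belongs to the edge $\RR_+f_l$; the edges $\RR_+e_k$ are handled symmetrically. With $R=\sum_k\xi_{kl}$ as in Lemma \ref{l:junction}, we will write
\begin{equation}\label{e:split}\chi R=\gamma_0+\gamma_1+\gamma_2,\end{equation}
where $\gamma_k$ is $(k,l)$-negligible and supported in a thin cone around the edge. Then \eqref{e:complete} applies with $\zeta_k=\chi\xi_{kl}-\gamma_k$. The errors in the positions $(k,l)$ are the $\gamma_k$, and the other six errors are of type (N1).

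To prove \eqref{e:split}, use coordinates $t=t_l$ and $v=(v_1,v_2,v_3)=(x',n_l)$, and write $R=R_0\,dt+\sum_{i=1}^3R_i\,dv_i$. The squares $m_0^2,m_1^2,m_2^2$ span the quadratic forms in $x'$. Hence every quadratic form in $v$ is a linear combination of quadratic monomials $p_2$, each of which involves only $m_k$ and $n_l$ for a single $k$. By Lemma \ref{l:junction}, the second order Taylor polynomial of $R_i$ in $v$ is a sum of terms $c(t)p_2$, where $c=\cO(\eps^3t^{-1})$ if $i=0$ and $c=\cO(\eps^2t^{-1})$ if $i\geq1$. For each such term, subtract from $\chi R$ the form
$$\chi c\,p_2\,dt\quad(i=0)\qquad\text{or}\qquad p_2\,d(\chi cv_i)\quad(i\geq1).$$
These forms are of types (N3) and (N2), respectively, for the corresponding $k$. The remainder $R'$ is $\cO(\eps^2r)$, and its coefficients vanish to third order at $v=0$.

Let $\tilde\chi$ be a cutoff in a slightly wider cone, with $\tilde\chi=1$ on the support of $\chi$. Let $R''$ be obtained from $R'$ by evaluating its coefficients at $n_l=0$. By Taylor's formula, $R'-R''$ is a sum of terms $n_lp_2\psi$ with $\psi=\cO(\eps^2r^{-2})$. So $\tilde\chi(R'-R'')$ is a sum of forms of type (N3). Finally, take a smooth partition of unity $\vartheta_0,\vartheta_1,\vartheta_2$ on the unit circle such that $\vartheta_k=0$ near $u_k$. Then $\tilde\chi R''$ is the sum of the three forms $\vartheta_k(x'/|x'|)\tilde\chi R''$, which are $C^1$ and of type (N4). Since $R'=\tilde\chi R'$, this proves \eqref{e:split}.
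\end{proof}

\section{A Hardy correction and the minimality of $E$}\label{s:hardy}

The forms $d\alpha_{kl}$ may have comass slightly greater than $1$ away from $Q_{kl}$. In this section, we lower the comass of all nine forms at once. Define
$$\phi_k(x')=(|x'|-s_k)(|x'|+2s_k)=|x'|^2+|x'|s_k-2s_k^2.$$
Since $\sum_ks_k=0$ and $\sum_ks_k^2=\frac32|x'|^2$, we have $\sum_k\phi_k=0$. Hence the forms
\begin{equation}\label{e:H}H_{kl}=\frac{\phi_k(x')}{r^2}\big(|x'|\,dt_l-t_l\,d|x'|\big)-\frac{\phi_l(x'')}{r^2}\big(|x''|\,ds_k-s_k\,d|x''|\big)\end{equation}
are balanced. They are $C^1$ away from the origin, because $\phi_k(x')\,d|x'|$ is homogeneous of degree $2$ in $x'$ and smooth for $x'\neq0$.

\begin{lemma}[Hardy forms]\label{l:hardy} On $\RR^4\setminus\{0\}$, we have $|H_{kl}|\leq CrD^2$, $|\nabla H_{kl}|\leq CD$, and
$$dH_{kl}(\tau_{kl})\geq\tfrac34\Delta^2,\qquad\Big(\frac{dr}r\wedge H_{kl}\Big)(\tau_{kl})\geq3D^2-8\Delta^2.$$
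\end{lemma}

\begin{proof} Let $H'$ be the first term in \eqref{e:H}. By continuity, we may assume that $x',x''\neq0$. Write $\phi=\phi_k(x')$ and $c=s_k/|x'|\in[-1,1]$. Then $\phi=r^2a'(1+2c)$ and $(1-c)a'=\mu'^2$. Also $|\nabla\phi|\leq Cr\sqrt{a'}$ and $|\phi|/|x'|\leq3r\mu'$. Together with \eqref{e:D}, these give the bounds on $H'$ and $\nabla H'$.

The derivatives of $|x'|$ and $\phi$ in the direction $e_k$ are $c$ and $(|x'|-s_k)^2/|x'|$. Put $q=(|x''|^2-t_l^2)/r^2$, and note that $0\leq q\leq\min\{1,2a''\}$. Since $H'(f_l)=\phi|x'|/r^2$ and $H'(e_k)=-\phi ct_l/r^2$, we compute
\begin{align*}dH'(\tau_{kl})&=\partial_{e_k}\Big(\frac{\phi|x'|}{r^2}\Big)+\partial_{f_l}\Big(\frac{\phi ct_l}{r^2}\Big)=\mu'^2+2c(1+2c)a'q,\\
\Big(\frac{dr}r\wedge H'\Big)(\tau_{kl})&=\frac{c\phi\,(|x'|^2+t_l^2)}{r^4}=c(1+2c)a'(1-q).\end{align*}
The factor $c(1+2c)$ is at least $-1/8$, and it is negative only when $c<0$, in which case $a'\leq\mu'^2$. So the first line is at least $\frac34\mu'^2$. Next, $3-5(1-c)\leq c(1+2c)\leq3$. So the second line is at least $3a'-5\mu'^2-6a'a''$.

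The second term in \eqref{e:H} obeys the same bounds with the two factors exchanged. Add the estimates, and use $12a'a''\leq3D^4\leq3\Delta^2$.
\end{proof}

\begin{theorem}[minimality]\label{t:min} There is an open ball $U$ about $0\in\RR^4$ such that $(E\cap U)\times\RR^N$ is a minimal set in $U\times\RR^N$ for every $N\geq0$.
\end{theorem}

\begin{proof} Let $c_0\in(0,1)$ be a constant to be chosen. With $\alpha_{kl}$ from Theorem \ref{t:approx}, put
$$\beta_{kl}=\alpha_{kl}-\alpha^0_{kl}-c_0\eps H_{kl}.$$
This family is balanced, and $|\beta_{kl}|+r|\nabla\beta_{kl}|\leq C\eps r$. Thus, in a small enough ball, $\Phi$ and $\beta_{kl}$ satisfy the size conditions of Theorem \ref{t:cal}. The corresponding $2$-forms are
$$\omega_{kl}=\Omega_{kl}+\eta,\qquad\text{where}\quad\eta=(d\alpha_{kl}-\Omega_{kl})-c_0\,d(\eps H_{kl}).$$
In what follows, $C$ does not depend on $c_0$. By Theorem \ref{t:approx} and Lemma \ref{l:hardy},
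\begin{equation}\label{e:eta1}|\eta|\leq C(\eps^2+c_0\eps)D.\end{equation}
In particular, $\eta=0$ on $Q_{kl}$, which gives condition (b).

By Lemma \ref{l:hardy} and \eqref{e:eps}, for small $r$,
$$d(\eps H_{kl})(\tau_{kl})\geq\tfrac34\eps\Delta^2+r\eps'(r)(3D^2-8\Delta^2)\geq\tfrac12\eps\Delta^2+\tfrac32\eps^2D^2.$$
On the other hand, $\eps^2D\Delta\leq\eps^{3/2}\Delta^2+\eps^{5/2}D^2$, so
$$(d\alpha_{kl}-\Omega_{kl})(\tau_{kl})\leq C\big(\eps^{3/2}\Delta^2+\eps^{5/2}D^2\big).$$
Hence, once $r$ is small in terms of $c_0$,
\begin{equation}\label{e:eta2}\eta(\tau_{kl})\leq-c_0\eps^2D^2.\end{equation}

Let $\hat\tau=\tau_{kl}/|\tau_{kl}|_g$. If $|\tau|_g=1$, then $\Omega_{kl}(\tau)=1-\frac12|\tau-\hat\tau|_g^2$. Therefore
$$\omega_{kl}(\tau)\leq1-\tfrac12|\tau-\hat\tau|_g^2+\eta(\hat\tau)+|\eta|_g|\tau-\hat\tau|_g\leq1+\eta(\hat\tau)+\tfrac12|\eta|_g^2.$$
By \eqref{e:eta1} and \eqref{e:eta2}, the right side is at most
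$$1-\Big(\frac{c_0}2-Cc_0^2-C\eps^2\Big)\eps^2D^2.$$
Choose $c_0$ so that $Cc_0\leq1/4$, and then choose the ball $B$ so small that $C\eps^2\leq c_0/4$ and \eqref{e:eta2} hold in $B$. Applying the resulting bound to $\pm\tau$ gives condition (a). The conclusion follows from Theorem \ref{t:cal}, with any ball $U\subseteq\Phi(B)$ centered at $0$.
\end{proof}

\section{Applications and future directions}\label{s:app}

We now read off the results announced in the introduction and pose two questions.

\subsection{Rates of convergence}

\begin{proof}[Proof of Theorem \ref{t:main}] The set $E\cap U$ is minimal by Theorem \ref{t:min}, and (i) was proved in \S\ref{s:surface}. The upper bound in (ii) holds because $\Phi=\id+O(\eps r)$.

For the lower bound, fix a small $r$ and write $\eps=\eps(r)$. By \eqref{e:eps} and Lemma \ref{l:straight}, $|\Phi(x)-(I-\eps S)x|\leq C\eps^2r$ whenever $|x|\leq2r$. If the lower bound fails, then there are scales $r_i\to0$ and orthogonal maps $O_i$ such that, with $\eps_i=\eps(r_i)$,
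$$\mD{0}{1}\big[(I-\eps_iS)X,\,O_iX\big]=o(\eps_i).$$
A subsequence of $O_i$ converges to a symmetry of $X$, so we may assume that $O_i\to I$. Comparing the two cones near the middle of each face shows that the planes of $(I-\eps_iS)Q_{kl}$ and $O_iQ_{kl}$ are at distance $o(\eps_i)$. Adjacent planes meet along an edge at a fixed angle, so corresponding edges are also at distance $o(\eps_i)$. Thus $e_0-\eps_if_0$ and $f_0-\eps_ie_0$ lie within $o(\eps_i)$ of the orthogonal lines $\RR O_ie_0$ and $\RR O_if_0$. But their inner product is $-2\eps_i$, a contradiction.

For (iii), the density of $X$ is $9\pi/4$, and $E$ is stationary. The monotonicity formula gives
$$\frac{\cH^2(E\cap B(0,r))}{r^2}-\frac{9\pi}4=\int_{E\cap B(0,r)}\frac{|y^\perp|^2}{|y|^4}\,d\cH^2(y),$$
where $y^\perp$ is the component of $y$ normal to $E$. The three planar faces contribute nothing. For $k\neq l$, identify $z$ with $z_1e_k+z_2f_l$ as before. Then $\rho\,\partial_\rho F_{kl}=F_{kl}-z$, so $F_{kl}^\perp=z^\perp$. By \eqref{e:T}, $z^\perp=\eps(Sz)^\perp+O(\eps^2\rho)$, and $|(Sz)^\perp|=(\sqrt3/2+o(1))\rho$. Up to factors $1+o(1)$, we have $\eps=\pi/(2\ell)$, $|y|=\rho\ell$, and $d\cH^2=\ell^2\rho\,d\rho\,d\theta$. So the integral equals
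$$(1+o(1))\cdot6\cdot\frac\pi2\int_{\log(1/r)}^\infty\frac{3\pi^2}{16}\,\frac{d\ell}{\ell^4}=\frac{3\pi^3/16+o(1)}{\log^3(1/r)}.\qedhere$$
\end{proof}

\subsection{Parameterizations and the full length property}

\begin{proof}[Proof of Corollary \ref{c:taylor}] Let $E'=E\times\RR^{d-2}\times\{0\}$ and $X'=X\times\RR^{d-2}\times\{0\}$, in a small ball of $\RR^n$. Composing a deformation with the orthogonal projection onto $\RR^{d+2}\times\{0\}$ does not increase the measure of the image. So $E'$ is minimal by Theorem \ref{t:min}. Suppose that $\Psi$ maps a cone $K$ onto $E'$ near $0$, and let $\varpi(r)$ denote the supremum in the statement. Blowing up at $0$ shows that $D\Psi(0)K=X'$. Since $|\Psi(x)-D\Psi(0)x|\leq|x|\varpi(|x|)$, we obtain
$$\mD{0}{r}[E,X]\leq\mD{0}{r}[E',X']\leq C\varpi(Cr)$$
for small $r$. Now apply Theorem \ref{t:main}(ii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:full}] If $X$ had the full length property, then David's theorem, as stated in Example \ref{ex:david}, would provide a $C^{1,\alpha}$ diffeomorphism fixing $0$ and taking $X$ to $E$ near $0$. The preceding proof, with $d=2$ and $n=4$, rules this out.
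\end{proof}

\begin{remark} Every tangent or pseudotangent set of $E$, in the sense of \cite{BL}, is a translate of a plane, of a triple junction, or of $X$. This follows from Lemma \ref{l:stat} and Theorem \ref{t:main}(i). So $E$ is locally well approximated by $\cM(4,2)$, and yet it has no $C^{1,\alpha}$ parameterization by members of that class near $0$. Thus, in the problem on higher regularity from \cite[\S9.5]{BL}, even exact minimality does not yield a H\"older estimate for this class. Likewise, $E$ shows that integrability cannot be dropped from the $C^{1,\alpha}$ regularity theorem in \cite[\S3]{CES}, even for minimizers.
\end{remark}

\subsection{Open problems} The exponent in Theorem \ref{t:main}(ii) reflects a degeneracy of order three in the length of geodesic nets. A degeneracy of higher order should produce slower convergence, provided that it occurs for a minimal cone.

\begin{problem} Given $\gamma>0$, is there a two-dimensional minimal set in some $\RR^n$ whose distance to a tangent cone decays more slowly than $\log^{-\gamma}(1/r)$? Is $1/\log(1/r)$ the slowest possible rate in $\RR^4$?
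\end{problem}

Our proof of minimality uses the structure of $Y\times Y$ in Lemma \ref{l:liang}, in the cancellation \eqref{e:alpha2}, and in the formula \eqref{e:H}. It would be useful to have an argument that does not depend on the cone.

\begin{problem} Determine the two-dimensional minimal cones $K$ such that every stationary set with tangent cone $K$ at a point is minimal in a neighborhood of that point.
\end{problem}

\end{document}
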